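\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\bx}{\mathbf x}
\newcommand{\bX}{\mathbf X}
\newcommand{\eps}{\epsilon}

\title{Private Density Estimation on the Hypercube:\\ Exact Minimax Risk and Free Adaptation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the estimation of a smooth density on $[0,1]^d$ under central differential privacy. The known adaptive estimators lose a logarithmic factor in the privacy term of the risk, and this loss has been claimed to be unavoidable. We show that adaptation costs nothing, not even a constant factor. First, we determine the exact asymptotic minimax risk over Sobolev ellipsoids under zero-concentrated differential privacy, for every smoothness, dimension and privacy regime. Second, we construct one private estimator that attains this risk on all the ellipsoids simultaneously. Third, under pure differential privacy, we give a polynomial-time estimator satisfying an oracle inequality with no logarithm and no remainder, for every square-integrable density. This last result contradicts the single-server case of a recent lower bound on the cost of adaptation.
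\end{abstract}

\section{Introduction}

Differential privacy \cite{DMNS} limits what a published statistic reveals about any one record. The limit also applies to tuning parameters: a bandwidth or cut-off chosen from the data must itself be computed privately. It is therefore natural to ask whether tuning has a statistical price under privacy, in problems where it has none without privacy.

We consider $n$ independent observations $X_1,\dots,X_n$ with density $f$ on $[0,1]^d$, and the squared $L^2$ loss. Lalanne and Gadat \cite{LG} showed that, for Sobolev smoothness $\beta$ and under $\rho$-zero-concentrated differential privacy ($\rho$-zCDP), the minimax risk has order
\begin{equation}\label{eq:rate}
n^{-\frac{2\beta}{2\beta+d}}+(n\sqrt\rho)^{-\frac{2\beta}{\beta+d}} .
\end{equation}
When $\beta$ is unknown, their Theorem 6.3 gives \eqref{eq:rate} with $\rho$ replaced by $\rho/\log n$, provided that $n$ and $n\sqrt{\rho/\log n}$ exceed a threshold depending on $\|f\|_\infty$. This article removes the logarithm and the dependence on $\|f\|_\infty$. It also replaces the order of magnitude \eqref{eq:rate} by an asymptotic equivalent, attained adaptively.

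\subsection{Related work}

\begin{table}[ht]
\centering\small
\caption{Comparison with earlier upper bounds in the central model.}\label{tab}
\medskip
\begin{tabular}{lccccc}
\toprule
Work & Privacy & Dimension & Adaptive & Privacy term & Exact constant\\
\midrule
\cite{LGG} & zCDP & $1$ & no & $(n\sqrt\rho)^{-2\beta/(\beta+1)}$ & no\\
\cite{LG} & zCDP & any & yes & $(n\sqrt{\rho/\log n})^{-2\beta/(\beta+d)}$ & no\\
\cite{CCV} & pure & $1$ & yes & $(n\eps/\sqrt{\log n})^{-2\beta/(\beta+1)}$ & no\\
Corollary \ref{cor:pure} & pure & any & yes & $(n\eps)^{-2\beta/(\beta+d)}$ & no\\
Theorem \ref{thm:main} & zCDP & any & yes & $(n\sqrt\rho)^{-2\beta/(\beta+d)}$ & yes\\
\bottomrule
\end{tabular}
\end{table}

\paragraph{Density estimation with differential privacy.}
Private histograms and projection estimators go back to \cite{WZ}. The dependence of the rate on the privacy budget was studied in \cite{BD,LGG,LG}. For known smoothness, pure privacy can be obtained by adding Laplace noise in a localized basis; see for instance \cite{LRIL}.

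\paragraph{Adaptation under privacy.}
The estimators of \cite{LG} divide the budget among all the candidate cut-offs, which produces the logarithm. Cai, Chakraborty and Vuursteen \cite{CCV} study federated privacy in dimension one. With a single server they obtain the same logarithmic loss under pure privacy, and they state a matching lower bound. Our results are incompatible with that lower bound (Section \ref{sec:pure}). For two-sample testing, Kim \cite{Kim} showed that adaptation leaves the privacy terms unchanged. Table \ref{tab} summarizes the estimation results.

\paragraph{Exact constants without privacy.}
The exact minimax risk over ellipsoids is due to Pinsker \cite{Pin}, and to Efroimovich and Pinsker \cite{EP} for densities. We borrow from this theory the shape of the optimal filter, the use of blockwise constant filters for adaptation \cite{Efr,CT}, and the van Trees method for lower bounds \cite{GL}. We know of no earlier result of Pinsker type under central privacy.

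\paragraph{Optimal noise and information bounds.}
Optimizing Gaussian noise for given linear queries is the idea of the matrix mechanism \cite{LHRMM}; for convolutions see \cite{FMN}. Nikolov and Tang \cite{NT} proved that such mechanisms are nearly optimal among unbiased ones. Our Lemma \ref{lem:info} is in the same spirit, but allows bias and has the sharp constant. Fisher information bounds under privacy appear in \cite{BCO,CCV24}. Privatizing the norm of an empirical mean, which is less sensitive than its square, is also the approach of \cite{KS} to kernel tests.

\subsection{Contributions}

\paragraph{The exact minimax risk.}
Over a Sobolev ellipsoid of smoothness $\beta>0$ and radius $L$, the $\rho$-zCDP minimax risk is asymptotically equivalent to
\[
\min_{M>0}\Big\{\frac{L^2}{M^{2\beta}}+\frac{A M^d}{n}+\frac{\Gamma^2M^{2d}}{n^2\rho}\Big\},
\]
with $A$ and $\Gamma$ given in \eqref{eq:AG} (Theorems \ref{thm:upper} and \ref{thm:lower}). We only require $n\to\infty$ and $n\sqrt\rho\to\infty$.

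\paragraph{Exact adaptivity.}
Our main result, Theorem \ref{thm:main}, is that one estimator attains this risk for every $\beta$ and $L$. It follows from an oracle inequality whose leading constant is arbitrarily close to one.

\paragraph{Pure privacy.}
Theorem \ref{thm:pure} is an oracle inequality under pure privacy, valid for all sample sizes, all budgets and all densities in $L^2$. It gives the optimal rate adaptively on the classes of \cite{LG}, and on the non-periodic Besov classes of \cite{CCV}. We do not determine the exact constant under pure privacy.

\subsection{Notations}

We write $\|\cdot\|$ for the $L^2([0,1]^d)$ or Euclidean norm, and identify the cube with the torus when translating points. Let $\Z^d_*=\Z^d\setminus\{0\}$. The real Fourier basis is $\phi_0=1$, $\phi_k=\sqrt2\cos(2\pi k\cdot x)$ if the first nonzero coordinate of $k$ is positive, and $\phi_k=\sqrt2\sin(2\pi k\cdot x)$ otherwise. We set $\theta_k=\int f\phi_k$. For a probability measure $\nu$, let $\hat\nu(\omega)=\int\cos(2\pi\omega\cdot t)\,\nu(dt)$.

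Asymptotic statements refer to $N:=\min\{n,n\sqrt\rho\}\to\infty$, with the dimension and the function class fixed. The letter $C$ denotes constants that may change from line to line and never depend on $n$ or on the privacy budget.

\section{Differential privacy}

Two datasets of size $n$ are neighbors if they differ in at most one record. A mechanism is $\eps$-DP (pure privacy) if its output laws $P,P'$ on any two neighbors satisfy $P\le e^\eps P'$. It is $\rho$-zCDP if their densities satisfy
\[
\int p^\alpha (p')^{1-\alpha}\le e^{\alpha(\alpha-1)\rho}\qquad\text{for all }\alpha>1 .
\]
We use the following standard facts \cite{DMNS,BS}. Both notions are preserved by post-processing, and budgets add under composition. An $\eps$-DP mechanism is $\eps^2/2$-zCDP. Adding independent Laplace noise of scale $\Delta_1/\eps$ to a vector of $\ell_1$-sensitivity $\Delta_1$ is $\eps$-DP. Adding independent Gaussian noise of variance $\Delta_2^2/(2\rho)$ to a vector of $\ell_2$-sensitivity $\Delta_2$ is $\rho$-zCDP.

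\begin{lemma}[Two stages on disjoint data]\label{lem:parallel}
Split the dataset into two fixed parts. Suppose that $\mathcal M_1$ acts on the first part, that $\mathcal M_2(\cdot,z)$ acts on the second, and that these mechanisms are all $\eps$-DP (respectively $\rho$-zCDP). Then so is the pair $(\mathcal M_1,\mathcal M_2(\cdot,\mathcal M_1))$.
\end{lemma}
\begin{proof}
If the modified record is in the first part, the pair is a post-processing of $\mathcal M_1$. Otherwise the law of $\mathcal M_1$ is unchanged, and we integrate the inequality that holds conditionally on $\mathcal M_1$.
\end{proof}

\section{Private linear estimators}\label{sec:linear}

\subsection{Filters with optimized Gaussian noise}

A \emph{filter} is a finitely supported map $\lambda:\Z^d_*\to[0,1]$ with $\lambda_k=\lambda_{-k}$. Its privacy cost will be measured by
\[
\gamma(\lambda)=\max_\nu\sum_k\lambda_k\sqrt{1-\hat\nu(k)},
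\]
where $\nu$ ranges over the probability measures on the torus. This function is convex and nondecreasing in each coordinate. Taking $\nu$ uniform for the first inequality, we have
\begin{equation}\label{eq:gammabounds}
\textstyle\sum_k\lambda_k\le\gamma(\lambda)\le\sqrt2\sum_k\lambda_k .
\end{equation}

\begin{lemma}[Noise allocation]\label{lem:weights}
For every filter $\lambda$ there are weights $w_k=w_{-k}>0$, indexed by its support, such that
\[
\sup_t\sum_kw_k\big(1-\cos(2\pi k\cdot t)\big)\le1
\qquad\text{and}\qquad
\sum_k\lambda_k^2/w_k=\gamma(\lambda)^2 .
\]
\end{lemma}
\begin{proof}See Appendix \ref{app:weights}.\end{proof}

Let $\tilde\theta_k=\frac1n\sum_i\phi_k(X_i)$, let the $\xi_k$ be independent standard Gaussian variables, and define
\[
\hat f_\lambda=1+\sum_{k:\lambda_k>0}\lambda_k\Big(\tilde\theta_k+\frac{\xi_k}{n\sqrt{\rho w_k}}\Big)\phi_k,
\qquad
\Psi_{n,\rho}(\lambda)=\frac1n\sum_k\lambda_k^2+\frac{\gamma(\lambda)^2}{n^2\rho}.
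\]

\begin{proposition}[Privacy and utility of $\hat f_\lambda$]\label{prop:gauss}
The estimator $\hat f_\lambda$ is $\rho$-zCDP. For every density $f\in L^2$,
\[
\E\|\hat f_\lambda-f\|^2\le R_f(\lambda):=\sum_{k\ne0}(1-\lambda_k)^2\theta_k^2+\Psi_{n,\rho}(\lambda).
\]
\end{proposition}
\begin{proof}See Appendix \ref{app:gauss}.\end{proof}

\subsection{Projections under pure privacy}

We consider two nested sequences of spaces $(S_j)_{j\ge0}$.
\begin{itemize}
\item[(T)] $S_j$ is spanned by the $\phi_k$ with $|k|_\infty<2^j$. We set $\kappa=2^d$.
\item[(P)] For a fixed $r\ge1$, $S_j$ consists of the functions that are polynomials of degree less than $r$ in each variable on every dyadic cube of side $2^{-j}$. We set $\kappa=r^{2d}$.
\end{itemize}
Let $f_j$ be the orthogonal projection of $f$ onto $S_j$. In both cases the projection kernel satisfies $K_{S_j}(x,x)\le\kappa2^{jd}$. For (P), this follows from the bound $\sqrt{2l+1}$ on the normalized Legendre polynomial of degree $l$ on $[0,1]$.

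\begin{proposition}\label{prop:laplace}
Let $C_0=8\cdot54^d$ in case (T) and $C_0=8r^{4d}$ in case (P). For each $j$ there is an $\eps$-DP estimator $\hat f_j$ such that, for every density $f\in L^2$,
\[
\E\|\hat f_j-f\|^2\le\|f-f_j\|^2+C_0\Big(\frac{2^{jd}}n+\frac{4^{jd}}{n^2\eps^2}\Big).
\]
\end{proposition}
\begin{proof}See Appendix \ref{app:laplace}.\end{proof}

\section{Upper-bounds on Sobolev ellipsoids}\label{sec:upper}

A \emph{symbol of order} $\beta>0$ is a continuous function $a:\R^d\to[0,\infty)$ that is positive away from $0$, even in each coordinate, and satisfies $a(s\omega)=s^\beta a(\omega)$ for $s>0$. For $L>0$, set
\[
\cE(a,L)=\Big\{f\in L^2\text{ a density}:\ \sum_{k\neq0}a(k)^2\theta_k^2\le L^2\Big\}.
\]
The usual Sobolev ball corresponds to $a(\omega)=\|2\pi\omega\|^\beta$. For integer $\beta$, take instead $a(\omega)^2=\sum_{|\alpha|=\beta}\prod_i(2\pi\omega_i)^{2\alpha_i}$. The periodic class of \cite{LG} then lies in $\cE(a,L)$ and contains all its trigonometric polynomials, so our exact results apply to that class too.

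Put $\ell=(1-a)_+$ and define
\begin{equation}\label{eq:AG}
A=\int_{\R^d}\ell^2,\qquad
\Gamma=\sup_\nu\Gamma_\nu,\qquad
\Gamma_\nu=\int_{\R^d}\ell(\omega)\sqrt{1-\hat\nu(\omega)}\,d\omega ,
\end{equation}
where $\nu$ now ranges over the probability measures on $\R^d$. Gaussian measures of growing variance show that $\Gamma\ge\int\ell$, and clearly $\Gamma\le\sqrt2\int\ell$. Finally, let
\begin{equation}\label{eq:rstar}
r^*=r^*_{n,\rho}(a,L)=\min_{M>0}\Big\{\frac{L^2}{M^{2\beta}}+\frac{AM^d}n+\frac{\Gamma^2M^{2d}}{n^2\rho}\Big\}.
\end{equation}
By the first-order condition, the minimizer satisfies
\begin{equation}\label{eq:Mstar}
M_*\asymp\min\big\{n^{\frac1{2\beta+d}},(n\sqrt\rho)^{\frac1{\beta+d}}\big\},
\end{equation}
and $r^*$ has the order \eqref{eq:rate}.

\begin{theorem}[Upper-bound for a known class]\label{thm:upper}
The filter $\lambda^*_k=\ell(k/M_*)$ satisfies
\[
\Psi_{n,\rho}(\lambda^*)\le(1+o(1))\Big(\frac{AM_*^d}n+\frac{\Gamma^2M_*^{2d}}{n^2\rho}\Big)
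\qquad\text{and}\qquad
\sup_{f\in\cE(a,L)}R_f(\lambda^*)\le(1+o(1))\,r^* .
\]
\end{theorem}
\begin{proof}See Appendix \ref{app:upper}.\end{proof}

\section{Lower-bounds and minimax optimality}\label{sec:lower}

\subsection{Quantitative lower-bound}

\begin{theorem}[Exact lower-bound]\label{thm:lower}
For every symbol $a$ and every $L>0$,
\[
\inf_{\hat f\ \rho\text{-zCDP}}\ \sup_{f\in\cE(a,L)}\E\|\hat f-f\|^2\ge(1-o(1))\,r^* .
\]
This remains true if $f$ is restricted to trigonometric polynomials with values in $[1/2,3/2]$.
\end{theorem}
\begin{proof}See Appendix \ref{app:lower}.\end{proof}

The proof rests on a Cram\'er--Rao inequality in which the sampling and privacy variances add up, each with its sharp constant.

\begin{lemma}[Private information inequality]\label{lem:info}
Let $\cF\subset\Z^d_*$ be finite and $f_\theta=1+\sum_{k\in\cF}\theta_k\phi_k$. Let $T$ be a bounded $\rho$-zCDP statistic with values in $\R^\cF$. Let $\mu(\theta)=\E_\theta T$, which is a polynomial in $\theta$, and let $b_k=\partial\mu_k/\partial\theta_k$. If $\rho\le1/64$ and $f_\theta\ge1-\eta>0$, then for every probability measure $\nu$ on the torus,
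\[
\E_\theta\|T-\mu(\theta)\|^2\ge\frac{1-\eta}n\sum_kb_k^2+\frac{\big(\sum_kb_k\sqrt{1-\hat\nu(k)}\big)^2}{n^2\rho\,(1+C\sqrt\rho)},
\]
with $C$ absolute. Without the last term, the inequality holds for every $\rho$.
\end{lemma}
\begin{proof}See Appendix \ref{app:info}.\end{proof}

\subsection{Qualitative implications}

\begin{itemize}
\item If $\rho\gg n^{-2\beta/(2\beta+d)}$, the last term of \eqref{eq:rstar} is negligible. Privacy then leaves Pinsker's non-private constant unchanged.
\item If $\rho\ll n^{-2\beta/(2\beta+d)}$, the middle term is negligible, and
\[
r^*\sim\Big(1+\frac\beta d\Big)L^{\frac{2d}{\beta+d}}\Big(\frac{d\,\Gamma^2}{\beta\,n^2\rho}\Big)^{\frac\beta{\beta+d}} .
\]
\item If the Fourier transform $\hat\ell$ is nonnegative, then $\Gamma=\int\ell$. Indeed, $\sqrt{1-x}\le1-x/2$ and $\int\ell\hat\nu=\int\hat\ell\,d\nu\ge0$. By P\'olya's criterion this applies to $a(\omega)=|2\pi\omega|^\beta$ with $d=1$ and $\beta\le1$, and gives $\Gamma=\beta/(\pi(\beta+1))$. For example, over periodic densities with $\int(f')^2\le L^2$, the minimax risk is equivalent to $L/(\pi n\sqrt\rho)$ when $n^{-2}\ll\rho\ll n^{-2/3}$.
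\end{itemize}

\section{Adaptivity}\label{sec:adapt}

\subsection{Private selection from block energies}

Consider a block of $D$ Fourier coefficients. Releasing the block with budget $\rho$ causes an error of norm about $D/(n\sqrt\rho)$. To decide whether the block is worth releasing, we only need its norm to that accuracy. The empirical norm is a single number of sensitivity $2\sqrt D/n$, so a budget of order $\rho/D$ suffices. These budgets are summable over dyadic scales. We can therefore inspect every scale first, and then give the full budget to the selected estimator.

\paragraph{Blocks.}
Let $(H_b)$ be finitely many pairwise orthogonal, finite-dimensional spaces of bounded functions, all orthogonal to the constants. Let $P_b$ be the projection onto $H_b$, let $K_b$ be its kernel, and let $e_b=\|P_bf\|^2$ be the energy of the block. Each block has an integer level $j(b)\ge0$ and a size $D_b\ge\sup_xK_b(x,x)$. We assume that, for some $\kappa\ge1$,
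\begin{equation}\label{eq:blocks}
\text{each level has at most $\kappa$ blocks,}\qquad \kappa^{-1}2^{j(b)d}\le D_b\le\kappa2^{j(b)d}.
\end{equation}

\paragraph{Private energies.}
Fix an integer $m$ with $2\le m\le n/5$, and set
\[
p_b=\frac1{2\kappa(j(b)+1)^2},\qquad \sigma_b=\frac{2\sqrt{D_b}}{m\eps p_b},\qquad v_b=\frac{D_b}n+\frac{D_b^2}{n^2\eps^2}.
\]
Divide the first $5m$ observations into five groups of size $m$. In each group, compute
\[
Y_b=\Big(\frac1{m^2}\sum_{i\ne i'}K_b(X_i,X_{i'})+\frac{D_b}m\Big)^{1/2},\qquad
\tilde e_b=\frac m{m-1}\Big((Y_b+\sigma_bZ_b)^2-\frac{D_b}m-2\sigma_b^2\Big),
\]
with fresh standard Laplace variables $Z_b$. The quantity under the root is nonnegative, by \eqref{eq:embed} below. Let $\hat e_b$ be the positive part of the median of the five values of $\tilde e_b$.

\paragraph{Selection.}
Let $\Lambda$ be a compact set of vectors $(\lambda_b)$ with entries in $[0,1]$, let $\Psi:\Lambda\to[0,\infty)$ be continuous, and let $\delta\in(0,1/2]$. Choose, measurably,
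\begin{equation}\label{eq:select}
\hat\lambda\in\operatorname*{argmin}_{\lambda\in\Lambda}\Big\{\sum_b(1-\lambda_b)^2\hat e_b+\Psi(\lambda)+2\delta\sum_b\lambda_bv_b\Big\}.
\end{equation}

\begin{theorem}[Private selection]\label{thm:select}
The vector $\hat\lambda$ is $\eps$-DP. Let $R(\lambda)=\|f-1-\sum_b\lambda_bP_bf\|^2+\Psi(\lambda)$. For every density $f\in L^2$ and every $\lambda\in\Lambda$,
\[
(1-\delta)\,\E R(\hat\lambda)\le(1+\delta)R(\lambda)+4\delta\sum_b\lambda_bv_b
+\frac{C\kappa^8}{\delta^5}\Big(\frac nm\Big)^9\Big(\frac{\|f\|^2}n+\frac1{n^2\eps^2}\Big),
\]
with $C$ absolute.
\end{theorem}
\begin{proof}See Appendix \ref{app:select}.\end{proof}

\subsection{Exact adaptivity under concentrated privacy}

Let $\eta\in\{1/2,1/4,1/8,\dots\}$, and let $J$ be the largest integer with $2^{Jd}\le n$. For $0\le j\le J$, level $j$ consists of the frequencies with $2^j\le|k|_\infty<2^{j+1}$. Two frequencies of level $j$ belong to the same block if they have the same vector $(\lfloor|k_i|/(\eta2^j)\rfloor)_{i\le d}$. The space $H_b$ is spanned by the corresponding $\phi_k$, and $D_b$ is their number. Let $\Lambda_\eta$ be the set of filters that are constant on each block and vanish outside the blocks.

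The estimator $\hat f^{\,\eta}$ has two stages.
\begin{enumerate}
\item Compute \eqref{eq:select} with $m=\lfloor\eta n/5\rfloor$, $\eps=\sqrt{2\rho}$, $\delta=\eta^2$, $\Lambda=\Lambda_\eta$ and $\Psi=\Psi_{n',\rho}$, where $n'=n-5m$.
\item Return $\hat f_{\hat\lambda}$, computed from the other $n'$ observations with budget $\rho$.
\end{enumerate}

\begin{theorem}[Sharp oracle inequality]\label{thm:oracle}
Let $n\ge10/\eta$ and $\rho>0$. The estimator $\hat f^{\,\eta}$ is $\rho$-zCDP. For every density $f\in L^2$,
\[
\E\|\hat f^{\,\eta}-f\|^2\le(1+C\eta)\min_{\lambda\in\Lambda_\eta}R_f(\lambda)+\frac{C_d}{\eta^{8d+19}}\Big(\frac{\|f\|^2}n+\frac1{n^2\rho}\Big),
\]
where $C$ is absolute and $C_d$ depends only on $d$.
\end{theorem}
\begin{proof}See Appendix \ref{app:oracle}.\end{proof}

\begin{theorem}[Main result]\label{thm:main}
For $N\ge100$, let $\hat f^\star=\hat f^{\,\eta}$, where $\eta$ is the largest power of $2$ not exceeding $1/\log N$. This estimator is $\rho$-zCDP and depends only on the data, $n$, $\rho$ and $d$. For every $\beta>0$, every symbol $a$ of order $\beta$ and every $L>0$,
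\[
\sup_{f\in\cE(a,L)}\E\|\hat f^\star-f\|^2\ \sim\ \inf_{\hat f\ \rho\text{-zCDP}}\ \sup_{f\in\cE(a,L)}\E\|\hat f-f\|^2\ \sim\ r^*_{n,\rho}(a,L).
\]
\end{theorem}
\begin{proof}See Appendix \ref{app:main}.\end{proof}

\paragraph{Comments.}
The oracle in \cite[Theorem 6.2]{LG} has its budget divided by the number of candidates, and its remainder depends on $\|f\|_\infty$. Here the oracle has the full budget. Theorem \ref{thm:main} covers $\beta\le d/2$, where the ellipsoids contain unbounded densities. Projecting $\hat f^\star$ onto the closed convex set of densities in $L^2$ gives a proper density with no larger loss.

\subsection{Adaptivity under pure privacy}\label{sec:pure}

\begin{theorem}[Oracle inequality under pure privacy]\label{thm:pure}
Consider the spaces (T) or (P). For all $n\ge1$ and $\eps>0$ there is an $\eps$-DP estimator $\hat f$, computable in polynomially many arithmetic operations in $n$, such that every density $f\in L^2$ satisfies
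\[
\E\|\hat f-f\|^2\le C\min_{j:\,2^{jd}\le n}\Big\{\|f-f_j\|^2+\frac{2^{jd}}n+\frac{4^{jd}}{n^2\eps^2}\Big\}.
\]
The constant $C$ depends only on $d$, and on $r$ in case (P).
\end{theorem}

\begin{corollary}\label{cor:pure}
If $n\eps\ge1$ and $\|f-f_j\|\le Q2^{-j\beta}$ for all $j$, the same estimator satisfies
\[
\E\|\hat f-f\|^2\le C(1+4^\beta Q^2)\Big(n^{-\frac{2\beta}{2\beta+d}}+(n\eps)^{-\frac{2\beta}{\beta+d}}\Big).
\]
\end{corollary}
\begin{proof}Both statements are proved in Appendix \ref{app:pure}.\end{proof}

\paragraph{Comments.}
In case (T), the approximation hypothesis holds on every ellipsoid $\cE(a,L)$. It also holds on the classes of \cite{LG} for all real $\beta>0$, by their Lemma 4.1 and Proposition E.1. Since $\eps$-DP implies $\eps^2/2$-zCDP, the rate is optimal by \eqref{eq:rate}. In case (P), the hypothesis holds on balls of the Besov spaces $B^\beta_{p,q}([0,1]^d)$ with $p\ge2$ and $\beta<r$. This is the standard Whitney estimate for piecewise polynomials \cite{DP}, and $Q$ is uniform for $\beta$ in compact subsets of $(0,r)$.

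\paragraph{On the lower bound of \cite{CCV}.}
For one server and $d=1$, Theorem 2.1 and Corollary 2.1 of \cite{CCV} consider the ratio of the risk to
\[
n^{-\frac{2\beta}{2\beta+1}}+\big(n^2\eps^2/\log n\big)^{-\frac{\beta}{\beta+1}} .
\]
They state that, for any private estimator, the supremum of this ratio over $\beta\in(\beta_-,\beta_+)$ and over balls of $B^\beta_{p,q}$, $p\ge2$, is bounded away from zero. Take $\eps=n^{-1/2}$, so that the privacy term dominates, and use (P) with $r>\beta_+$. By Corollary \ref{cor:pure}, the supremum is $O\big((\log n)^{-\beta_-/(\beta_-+1)}\big)$, which tends to zero. Hence that lower bound cannot hold as stated in the central model. We make no claim about the local model or about their results on pointwise risk.

\appendix

\section{Proofs of Section \ref{sec:linear}}

\subsection{Proof of Lemma \ref{lem:weights}}\label{app:weights}

Assume $\lambda\ne0$. A maximizer $\nu$ in the definition of $\gamma(\lambda)$ exists by weak compactness. Put $q_k=1-\hat\nu(k)$ on the support of $\lambda$. The vector $(q_k)$ is unique by strict concavity.

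Every $q_k$ is positive. Otherwise, mixing $\nu$ with a small mass $s$ of the uniform measure would increase the objective by at least $\lambda_k\sqrt s-O(s)$. We may therefore differentiate along $(1-s)\nu+s\delta_t$ at $s=0$. Optimality gives, for every $t$,
\[
\sum_k\frac{\lambda_k\,(1-\cos(2\pi k\cdot t))}{\sqrt{q_k}}\le\sum_k\lambda_k\sqrt{q_k}=\gamma(\lambda).
\]
The weights $w_k=\lambda_k/(\gamma(\lambda)\sqrt{q_k})$ have both required properties. \qed

\subsection{Proof of Proposition \ref{prop:gauss}}\label{app:gauss}

Grouping $k$ with $-k$ gives
\[
\sum_kw_k(\phi_k(x)-\phi_k(y))^2=2\sum_kw_k\big(1-\cos(2\pi k\cdot(x-y))\big)\le2 .
\]
Thus $(\sqrt{w_k}\tilde\theta_k)_k$ has $\ell_2$-sensitivity at most $\sqrt2/n$, and Gaussian noise of variance $1/(n^2\rho)$ makes it $\rho$-zCDP. The estimator is a function of this noisy vector.

Since $\phi_k^2+\phi_{-k}^2=2$, we have $\Var\tilde\theta_k+\Var\tilde\theta_{-k}\le2/n$. The added noise contributes $\sum_k\lambda_k^2/(n^2\rho w_k)=\gamma(\lambda)^2/(n^2\rho)$. Parseval's identity completes the proof. \qed

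\subsection{Proof of Proposition \ref{prop:laplace}}\label{app:laplace}

The empirical projection $\tilde f_j=\frac1n\sum_iK_{S_j}(X_i,\cdot)$ has mean $f_j$ and integrated variance at most $\kappa2^{jd}/n$. In each case we add independent centered noise to it.

\emph{Case (P).} Use the orthonormal basis of rescaled tensor Legendre polynomials. At most $r^d$ of its $r^d2^{jd}$ elements are nonzero at a given point. By Cauchy--Schwarz, the empirical coefficients have $\ell_1$-sensitivity at most $2r^{3d/2}2^{jd/2}/n$. The Laplace mechanism adds a total variance of $8r^{4d}4^{jd}/(n\eps)^2$.

\emph{Case (T).} Put $p=2^j$, and let $F_p(t)=\sum_{|l|<p}(1-|l|/p)e^{2\pi\mathrm ilt}\ge0$ be the Fej\'er kernel. The de la Vall\'ee Poussin kernel $V(x)=\prod_i(2F_{2p}-F_p)(x_i)$ has degree less than $2p$ in each variable, and its Fourier coefficients equal $1$ for $|k|_\infty\le p$.

Let $\mathcal G$ be the regular grid of the torus with $G=(3p)^d$ points. Averaging over $\mathcal G$ integrates exactly all trigonometric polynomials of degree less than $3p$ in each variable. Hence, for all $x$ and $|k|_\infty<p$,
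\[
\frac1G\sum_{z\in\mathcal G}|V(z-x)|\le3^d,\qquad
\frac1G\sum_{z\in\mathcal G}V(z-x)\phi_k(z)=\phi_k(x),\qquad
\frac1G\sum_{z\in\mathcal G}\phi_k(z)^2=1 .
\]
By the first relation, the vector $(\frac1n\sum_iV(z-X_i))_{z\in\mathcal G}$ has $\ell_1$-sensitivity at most $2\cdot3^dG/n$. Let $y$ be its release by the Laplace mechanism, and estimate $\theta_k$ by $G^{-1}\sum_zy_z\phi_k(z)$. By the other two relations, this is $\tilde\theta_k$ plus centered noise of variance $8\cdot9^dG/(n\eps)^2$. There are at most $(2p)^d$ coefficients, so the total is at most $8\cdot54^d4^{jd}/(n\eps)^2$. \qed

\section{Proofs of Section \ref{sec:upper}}

\subsection{Proof of Theorem \ref{thm:upper}}\label{app:upper}

Write $M=M_*$, which tends to infinity. Since $1-\lambda^*_k\le M^{-\beta}a(k)$, the squared bias is at most $L^2M^{-2\beta}$. Riemann sums give $\sum_k(\lambda_k^*)^2\sim AM^d$. It remains to prove that $\gamma(\lambda^*)\le(\Gamma+o(1))M^d$.

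Let $\nu$ be a probability measure on the torus. The function $\Delta(\omega)=\prod_i(1-|\omega_i|)_+$ has a nonnegative Fourier transform $\hat\Delta$. Poisson summation gives
\[
\sum_{k\in\Z^d}\Delta(\omega-k)e^{2\pi\mathrm ik\cdot t}=\sum_{l\in\Z^d}\hat\Delta(t+l)e^{2\pi\mathrm i\omega\cdot(t+l)} .
\]
Taking $\omega=0$ shows that $\sum_l\hat\Delta(t+l)=1$. Draw $t\sim\nu$, then draw $l$ with probability $\hat\Delta(t+l)$, and let $\nu'$ be the law of $t+l$ on $\R^d$. Then $\hat\nu'(\omega)=\sum_k\Delta(\omega-k)\hat\nu(k)$. Since $\sum_k\Delta(\omega-k)=1$, concavity yields
\[
\sqrt{1-\hat\nu'(\omega)}\ge\sum_k\Delta(\omega-k)\sqrt{1-\hat\nu(k)} .
\]
Multiply by $\ell(\omega/M)$ and integrate. After rescaling $\nu'$, the definition of $\Gamma$ bounds the left side by $M^d\Gamma$. Therefore
\[
M^d\Gamma\ge\sum_k\sqrt{1-\hat\nu(k)}\int\Delta(\omega-k)\ell(\omega/M)\,d\omega\ge\sum_k\lambda_k^*\sqrt{1-\hat\nu(k)}-o(M^d).
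\]
The error is uniform in $\nu$, because $\ell$ is uniformly continuous and $\lambda^*$ has $O(M^d)$ nonzero entries. \qed

\section{Proofs of Section \ref{sec:lower}}

\subsection{Proof of Lemma \ref{lem:info}}\label{app:info}

\paragraph{Three neighbors.}
Let $p,p',p''$ be the output densities on three pairwise neighboring datasets. Their laws are mutually absolutely continuous. We first show that, for $\rho\le1/64$,
\begin{equation}\label{eq:three}
\int\frac{(p''-p')^2}{p}\le\chi:=2\rho(1+C\sqrt\rho).
\end{equation}
Put $U=p''/p'$ and $W=p'/p$, and let $\E'$ denote expectation under $p'$. The left side of \eqref{eq:three} equals
\[
\E'[(U-1)^2W]\le\E'(U-1)^2+\big(\E'(U-1)^4\big)^{1/2}\big(\E'(W-1)^2\big)^{1/2}.
\]
Privacy at orders $2$ and $3$ gives $\E'(U-1)^2\le e^{2\rho}-1$ and $\E'W^2\le e^{6\rho}$. Since $\E'W\ge1$, we get $\E'(W-1)^2\le e^{6\rho}-1$.

Now let $\alpha=\rho^{-1/2}\ge8$. Privacy at orders $\alpha$ and $\alpha+1$ gives $\E'U^{\alpha}\le e$ and $\E'U^{-\alpha}\le e^2$. So $Z=\alpha|\log U|$ satisfies $\E'e^Z\le e+e^2$. As $|U-1|\le\sqrt\rho\,Ze^{Z/8}$, it follows that $\E'(U-1)^4\le C\rho^2$. These bounds prove \eqref{eq:three}.

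\paragraph{Sampling variance.}
Let $H(\bx)$ and $\Sigma(\bx)$ be the mean and covariance of $T$ on the dataset $\bx$. For $\bX\sim f_\theta^{\otimes n}$,
\[
\E_\theta\|T-\mu(\theta)\|^2=\sum_k\Var_\theta H_k(\bX)+\E_\theta\operatorname{tr}\Sigma(\bX).
\]
The score $\sum_i\phi_k(X_i)/f_\theta(X_i)$ is centered, has variance at most $n/(1-\eta)$, and has covariance $b_k$ with $H_k(\bX)$. Hence $\Var_\theta H_k(\bX)\ge(1-\eta)b_k^2/n$. This step does not use privacy.

\paragraph{Privacy variance.}
Write $\bx^{i,y}$ for $\bx$ with its $i$th record replaced by $y$, and put $G_i(y)=\E_\theta H(\bX^{i,y})$. Differentiating $f_\theta^{\otimes n}$ gives $b_k=\sum_i\int G_{i,k}\phi_k$.

Let $p,p',p''$ correspond to $\bx$, $\bx^{i,y}$ and $\bx^{i,y'}$. For any vector $u$, Cauchy--Schwarz and \eqref{eq:three} give
\begin{equation}\label{eq:HCR}
\big|\langle u,H(\bx^{i,y'})-H(\bx^{i,y})\rangle\big|
=\Big|\int\langle u,T-H(\bx)\rangle(p''-p')\Big|\le\sqrt{\chi\,u^\top\Sigma(\bx)u}.
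\end{equation}

Let $y$ be uniform on the torus and $t\sim\nu$, independent of each other and of $\bX$, and set $y'=y+t$. Put $g_k=\sqrt{1-\hat\nu(k)}$. We have $\phi_k(y+t)+\phi_k(y-t)=2\cos(2\pi k\cdot t)\phi_k(y)$. Consequently, every bounded function $G$ satisfies
\begin{equation}\label{eq:shift}
\E\big[(G(y')-G(y))(\phi_k(y')-\phi_k(y))\big]=2g_k^2\int G\phi_k .
\end{equation}
Choose $u_k=(\phi_k(y')-\phi_k(y))/g_k$, or $u_k=0$ if $g_k=0$. Applying \eqref{eq:shift} to the basis functions shows that $\E uu^\top$ is diagonal with entries at most $2$. Applying it to $G_{i,k}$ shows that
\[
\E\langle u,G_i(y')-G_i(y)\rangle=2\sum_kg_k\int G_{i,k}\phi_k .
\]
Take expectations in \eqref{eq:HCR} with $\bx=\bX$, use Jensen's inequality and the independence of $u$ and $\bX$, and sum over $i$. We obtain
\[
2\Big|\sum_kg_kb_k\Big|\le n\sqrt{2\chi\,\E_\theta\operatorname{tr}\Sigma(\bX)} .
\]
Squaring gives the second term of the lemma. \qed

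\subsection{Proof of Theorem \ref{thm:lower}}\label{app:lower}

Fix $\eta\in(0,1/2)$. Passing to subsequences, we may assume that either $\rho\to0$ or $\rho$ is bounded away from $0$. In the first case, fix $\nu$ on $\R^d$ with $\Gamma_\nu^2\ge(1-\eta)\Gamma^2$. In the second, take $\nu=\delta_0$, so that all the privacy terms below vanish. Constants may depend on $\eta$, $\nu$, $a$, $L$ and $d$.

\paragraph{The prior variances.}
Put $g=\sqrt{1-\hat\nu}$, $A'=\int a\ell>0$ and $\Gamma'=\int_{\{a<1\}}ag$. Define $M$ by
\begin{equation}\label{eq:M}
\frac{A'M^{2\beta+d}}n+\frac{\Gamma_\nu\Gamma'M^{2\beta+2d}}{n^2\rho}=(1-\eta)L^2 .
\end{equation}
Then $M\to\infty$. On $\cF=\{k\ne0:a(k/M)<1\}$, set
\[
\lambda_k=\ell(k/M),\qquad g_k=g(k/M),\qquad S=\sum_k\lambda_kg_k,\qquad
\tau_k=\frac1{a(k/M)}\Big(\frac{\lambda_k}n+\frac{Sg_k}{n^2\rho}\Big)>0 .
\]
The numbers $g_k$ have the form required by Lemma \ref{lem:info}: use the law of $t/M$ modulo $\Z^d$, with $t\sim\nu$. By homogeneity, $\{a=1\}$ is a null set, so Riemann sums and \eqref{eq:M} give
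\begin{equation}\label{eq:riemann}
S=(\Gamma_\nu+o(1))M^d,\qquad\sum_k\lambda_k^2\sim AM^d,\qquad\sum_ka(k)^2\tau_k\to(1-\eta)L^2 .
\end{equation}
(If $\nu=\delta_0$, then $S=0$ exactly.) Equation \eqref{eq:M} also gives $\lambda_k/n+Sg_k/(n^2\rho)\le CM^{-2\beta-d}$. Since $a(k)<M^\beta$ on $\cF$ and $\inf_{k\ne0}a(k)>0$, we deduce
\begin{equation}\label{eq:small}
\max_ka(k)^2\tau_k\le CM^{-d},\qquad\sum_k\tau_k\le CM^{-\beta}.
\end{equation}

\paragraph{A prior supported in the class.}
Write $\theta_k=\sqrt{\tau_k}\,\xi_k$, let $\varphi$ be the standard Gaussian density on $\R^\cF$, and let
\[
\Omega=\Big\{\xi:\ \sum_ka(k)^2\theta_k^2\le(1-\eta/2)L^2,\quad\|f_\theta-1\|_\infty\le\eta/2\Big\}.
\]
We claim that $\alpha:=\int_{\Omega^c}\varphi\to0$. The first condition holds with probability tending to one, by \eqref{eq:riemann}, \eqref{eq:small} and Chebyshev's inequality. For the second, fix an integer $s>d/\beta$. The trigonometric polynomial $(f_\theta-1)^s$ has at most $CM^d$ frequencies. By Cauchy--Schwarz and Gaussian moments,
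\[
\E\|f_\theta-1\|_\infty^{2s}\le CM^d\,\E\int(f_\theta-1)^{2s}\le CM^{d-\beta s}\to0 .
\]
This proves the claim.

Let $\psi(\xi)=(1-\operatorname{dist}(\xi,\Omega))_+$, and give $\xi$ the density proportional to $\psi^2\varphi$. The normalizing constant is at least $1-\alpha$. By \eqref{eq:small}, moving $\xi$ by a distance at most $1$ changes $(\sum_ka(k)^2\theta_k^2)^{1/2}$ by $O(M^{-d/2})$, and $\|f_\theta-1\|_\infty$ by $O(M^{-\beta/2})$. So for large $M$, on the support of the prior, $f_\theta\in\cE(a,L)$ and $\|f_\theta-1\|_\infty\le\eta$.

Let $\pi$ be the resulting density of $\theta$. Its square root is Lipschitz and compactly supported. We have $2\partial_k(\psi\sqrt\varphi)=(2\partial_k\psi-\xi_k\psi)\sqrt\varphi$, and $|\partial_k\psi|\le\mathbf 1_{\Omega^c}$ almost everywhere. Hence, uniformly in $k$,
\[
I_k:=4\int\Big(\frac{\partial\sqrt\pi}{\partial\theta_k}\Big)^2\le\frac{(1+2\sqrt\alpha)^2}{(1-\alpha)\tau_k}=\frac{1+o(1)}{\tau_k}.
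\]

\paragraph{The Bayes risk.}
Let $\hat f$ be $\rho$-zCDP, and let $T_k$ be $\int\hat f\phi_k$ clipped to $[-1,1]$. Then $T$ is $\rho$-zCDP, and $\|\hat f-f_\theta\|^2\ge\|T-\theta\|^2$ on the support of $\pi$. With the notation of Lemma \ref{lem:info}, put $\bar b_k=\int b_k\pi$. Integration by parts and Cauchy--Schwarz give
\[
(1-\bar b_k)^2=\Big(\int(\mu_k-\theta_k)\,\partial_k\pi\Big)^2\le I_k\int(\mu_k-\theta_k)^2\pi .
\]
This bounds the squared bias. Lemma \ref{lem:info} and Jensen's inequality bound the variance. Together they show that the Bayes risk is at least $(1-\eta-o(1))\,\mathcal Q(\bar b)$, uniformly in $\hat f$, where
\[
\mathcal Q(b)=\sum_k\tau_k(1-b_k)^2+\frac1n\sum_kb_k^2+\frac1{n^2\rho}\Big(\sum_kb_kg_k\Big)^2 .
\]
The function $\mathcal Q$ is convex. By the choice of $\tau$, its gradient vanishes at $b=\lambda$. Using $1-\lambda_k=M^{-\beta}a(k)$ and \eqref{eq:riemann}, we find
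\[
\mathcal Q(\bar b)\ge\mathcal Q(\lambda)=(1+o(1))\Big(\frac{(1-\eta)L^2}{M^{2\beta}}+\frac{AM^d}n+\frac{\Gamma_\nu^2M^{2d}}{n^2\rho}\Big).
\]
If $\rho\to0$, the bracket is at least $(1-\eta)r^*$ by the choice of $\nu$. If $\rho$ is bounded away from $0$, then $M\asymp n^{1/(2\beta+d)}$. The missing term $\Gamma^2M^{2d}/(n^2\rho)$ is then $o(M^d/n)$, so the bracket is at least $(1-\eta-o(1))r^*$. Letting $\eta\to0$ completes the proof. \qed

\section{Proofs of Section \ref{sec:adapt}}

\subsection{Proof of Theorem \ref{thm:select}}\label{app:select}

\paragraph{Privacy.}
Fix a group and a block. Let $(\mathbf e_i)$ be the canonical basis of $\R^m$, and define
\[
z_i(x)=\big(K_b(x,\cdot),\sqrt{D_b-K_b(x,x)}\,\mathbf e_i\big)\in H_b\oplus\R^m .
\]
Then $\|z_i(x)\|^2=D_b$, and $\langle z_i(x),z_{i'}(y)\rangle=K_b(x,y)$ for $i\ne i'$. Thus
\begin{equation}\label{eq:embed}
Y_b=\Big\|\frac1m\sum_iz_i(X_i)\Big\| .
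\end{equation}
So $Y_b$ has sensitivity at most $2\sqrt{D_b}/m$, and $Y_b+\sigma_bZ_b$ is $\eps p_b$-DP. We have $\sum_bp_b\le\frac12\sum_{j\ge1}j^{-2}<1$, and each record belongs to at most one group. Hence $\hat\lambda$ is $\eps$-DP.

\paragraph{Variance in one group.}
We drop the index $b$ and put $h=n/m$. Let $U=\frac1{m(m-1)}\sum_{i\ne i'}K(X_i,X_{i'})$, so that $\E U=e$ and $\E Y^2\le e+D/m$. Then
\[
\tilde e=U+\frac m{m-1}\big(2\sigma YZ+\sigma^2(Z^2-2)\big),
\]
and $\tilde e$ is unbiased. Using $\|Pf\|_\infty\le\sqrt{De}$ and $2f(x)f(y)\le f(x)^2+f(y)^2$, we get
\[
\E(Pf(X_1))^2\le\sqrt D\,\|f\|\,e,\qquad
\E K(X_1,X_2)^2\le\int f(x)^2K(x,x)\,dx\le D\|f\|^2 .
\]
Hoeffding's variance formula for $U$-statistics, with $\E Z^2=2$, $\E Z^3=0$ and $\E Z^4=24$, gives
\[
s^2:=\Var\tilde e\le\frac{4\sqrt D\|f\|e}m+\frac{4D\|f\|^2}{m^2}+32\sigma^2\Big(e+\frac Dm\Big)+80\sigma^4 .
\]
Set $u=\sqrt D\|f\|/m+\sigma^2$ and $W=e+v$. Since $D/m\le hv$, we have $s^2\le Chu(W+u)$.

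\paragraph{Deviations of the median.}
If $|\hat e-e|>x$, then at least three of the five independent estimates are more than $x$ away from $e$. By Chebyshev's inequality, this has probability at most $10s^6/x^6$. Therefore $\zeta:=(|\hat e-e|-\delta W)_+$ satisfies
\[
\E\zeta\le\int_{\delta W}^\infty\min\{1,10s^6x^{-6}\}\,dx\le C\min\{s,\ s^6(\delta W)^{-5}\}.
\]
If $u\le W$, the second bound is at most $Ch^3\delta^{-5}u^3/W^2$. If $u>W$, the first is at most $C\sqrt h\,u$. In both cases,
\[
\E\zeta\le Ch^3\delta^{-5}\,\Phi(u),\qquad\Phi(u):=\min\{u,u^3/v^2\}.
\]
The function $\Phi$ is increasing, and $\Phi(cu)\le c^3\Phi(u)$ for $c\ge1$. We may thus treat the two terms of $u$ separately, at the cost of a factor $8$. For the first we use $v\ge D/n$, and for the second $v\ge D^2/(n\eps)^2$. Restoring the index,
\[
\E\zeta_b\le\frac{Ch^9}{\delta^5}\bigg(\frac{\|f\|^2}n\min\Big\{\frac{\sqrt{D_b}}{\|f\|},\frac{\|f\|}{\sqrt{D_b}}\Big\}+\frac1{n^2\eps^2\,p_b^6D_b}\bigg).
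\]
By \eqref{eq:blocks}, the sum of the minima is bounded by two geometric series, and is at most $C\kappa^{3/2}$. Also $\sum_bp_b^{-6}D_b^{-1}\le64\kappa^8\sum_j(j+1)^{12}2^{-j}$. Hence
\begin{equation}\label{eq:zeta}
\sum_b\E\zeta_b\le C\kappa^8h^9\delta^{-5}\Big(\frac{\|f\|^2}n+\frac1{n^2\eps^2}\Big).
\end{equation}

\paragraph{The selection rule.}
We have $R(\lambda)=c_f+\sum_b(1-\lambda_b)^2e_b+\Psi(\lambda)$, where $c_f\ge0$ does not depend on $\lambda$. Put $c_b=(1-\lambda_b)^2-(1-\hat\lambda_b)^2$. By \eqref{eq:select},
\[
R(\hat\lambda)\le R(\lambda)+2\delta\sum_b(\lambda_b-\hat\lambda_b)v_b+\sum_b|c_b|(\delta e_b+\delta v_b+\zeta_b).
\]
In the three terms of the last sum, bound $|c_b|$ by $(1-\lambda_b)^2+(1-\hat\lambda_b)^2$, by $2(\lambda_b+\hat\lambda_b)$ and by $1$, respectively. The terms $\hat\lambda_bv_b$ cancel, leaving
\[
(1-\delta)R(\hat\lambda)\le(1+\delta)R(\lambda)+4\delta\sum_b\lambda_bv_b+\sum_b\zeta_b .
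\]
Take expectations and apply \eqref{eq:zeta}. \qed

\subsection{Proof of Theorem \ref{thm:oracle}}\label{app:oracle}

Each block is stable under $k\mapsto-k$, so $K_b(x,x)=D_b$. A level has at most $(2/\eta)^d$ blocks, and $D_b\le4^d2^{jd}$ at level $j$. If $\eta2^j\ge1$, it is an integer dividing $2^j$, and every block of level $j$ contains a lattice cube of side $\eta2^j$. So $D_b\ge(\eta2^j)^d$, and this bound is trivial if $\eta2^j<1$. Thus \eqref{eq:blocks} holds with $\kappa=(2/\eta)^d$. Moreover $m\ge2$, $n/m\le10/\eta$ and $n'\ge(1-\eta)n$.

The first stage is $\sqrt{2\rho}$-DP, hence $\rho$-zCDP. Privacy follows from Proposition \ref{prop:gauss} and Lemma \ref{lem:parallel}. The two stages use independent data, so Proposition \ref{prop:gauss} also gives $\E\|\hat f^{\,\eta}-f\|^2\le\E R(\hat\lambda)$.

Given $\lambda\in\Lambda_\eta$, let $\lambda'$ be obtained by setting to zero its entries smaller than $\eta$. This multiplies the squared bias by at most $(1-\eta)^{-2}$, and does not increase $\Psi$. Since $\Psi_{n',\rho}\le(1-\eta)^{-2}\Psi_{n,\rho}$, we get $R(\lambda')\le(1-\eta)^{-2}R_f(\lambda)$. By \eqref{eq:gammabounds}, $\gamma(\lambda')^2\ge\sum_b(\lambda'_b)^2D_b^2$, and so
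\[
\sum_b\lambda_b'v_b\le\eta^{-1}\sum_b(\lambda'_b)^2v_b\le\eta^{-1}\Psi_{n',\rho}(\lambda')\le\eta^{-1}R(\lambda').
\]
Apply Theorem \ref{thm:select} to $\lambda'$ with $\delta=\eta^2$. The factor in front of $R_f(\lambda)$ is at most
\[
\frac{1+4\eta+\eta^2}{(1-\eta^2)(1-\eta)^2}\le1+C\eta ,
\]
and $\kappa^8(n/m)^9\delta^{-5}\le C_d\,\eta^{-8d-19}$. \qed

\subsection{Proof of Theorem \ref{thm:main}}\label{app:main}

For $N\ge100$ we have $10/\eta\le20\log N\le n$, so Theorem \ref{thm:oracle} applies. By Theorem \ref{thm:lower}, it suffices to bound the maximal risk of $\hat f^\star$ by $(1+o(1))r^*$.

By \eqref{eq:Mstar}, $M_*=o(n^{1/d})$. So for large $N$ the blocks cover the support of $\lambda^*$. Define $\lambda\in\Lambda_\eta$ on each block as the minimum of $\lambda^*$ over that block. Then $\Psi_{n,\rho}(\lambda)\le\Psi_{n,\rho}(\lambda^*)$.

Suppose that $k$ and $k'$ belong to one block of level $j$. The vectors $2^{-j}(|k_i|)_i$ and $2^{-j}(|k'_i|)_i$ lie in $\{1\le|\omega|_\infty\le2\}$, and their coordinates differ by at most $\eta$. On this set $a$ is uniformly continuous and bounded away from zero. Since $\eta\to0$, homogeneity gives $a(k')\le(1+o(1))a(k)$, uniformly over the blocks. It follows that
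\[
1-\lambda_k\le(1+o(1))M_*^{-\beta}a(k)\qquad\text{for all }k\ne0 ,
\]
including the frequencies outside the blocks, where $a(k)\ge M_*^\beta$. The squared bias is therefore at most $(1+o(1))L^2M_*^{-2\beta}$. With Theorem \ref{thm:upper}, this gives $\sup_{\cE(a,L)}R_f(\lambda)\le(1+o(1))r^*$.

Finally, $\|f\|^2\le1+L^2/\inf_{k\ne0}a(k)^2$ on $\cE(a,L)$. The remainder in Theorem \ref{thm:oracle} is thus at most $C(\log N)^{8d+19}(n^{-1}+n^{-2}\rho^{-1})$. On the other hand, \eqref{eq:rstar} and \eqref{eq:Mstar} give
\[
r^*\ge C^{-1}N^{d/(2\beta+d)}(n^{-1}+n^{-2}\rho^{-1}).
\]
The remainder is $o(r^*)$. \qed

\subsection{Proofs of Theorem \ref{thm:pure} and Corollary \ref{cor:pure}}\label{app:pure}

Since $f_j=\E K_{S_j}(X_1,\cdot)$, Jensen's inequality gives $\|f_j\|^2\le\kappa2^{jd}$. Hence, for every $j$,
\begin{equation}\label{eq:absorb}
\|f\|^2\le\|f-f_j\|^2+\kappa2^{jd}.
\end{equation}
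If $n<20$, return the constant $1$. Its risk is at most $\|f\|^2$, and \eqref{eq:absorb} proves the theorem.

Let $n\ge20$, and let $J$ be the largest integer with $2^{Jd}\le n$. Use one block per level $j\le J$. The space $H_0$ is the orthogonal complement of the constants in $S_0$, and $H_j$ is that of $S_{j-1}$ in $S_j$. With $D_j=\kappa2^{jd}$, condition \eqref{eq:blocks} holds. Take $m=\lfloor n/10\rfloor$ and $\delta=1/2$, so that $n/m\le20$ and $n'=n-5m\ge n/2$. Let $\Lambda$ consist of the vectors $\lambda^{(j)}=(\mathbf 1_{b\le j})_b$ for $j\le J$, with
\[
\Psi(\lambda^{(j)})=C_0\Big(\frac{2^{jd}}{n'}+\frac{4^{jd}}{(n'\eps)^2}\Big).
\]
Select an index by \eqref{eq:select}, and apply the estimator of Proposition \ref{prop:laplace} with that index to the other $n'$ observations. The result is $\eps$-DP by Lemma \ref{lem:parallel}, and its risk is at most $\E R(\hat\lambda)$.

Now $R(\lambda^{(j)})=\|f-f_j\|^2+\Psi(\lambda^{(j)})$, and $\sum_{b\le j}v_b\le C(2^{jd}/n+4^{jd}/(n\eps)^2)$. By \eqref{eq:absorb}, the remainder of Theorem \ref{thm:select} is also at most a constant times the quantity minimized in Theorem \ref{thm:pure}, for every $j$. This proves the oracle inequality. There are $J+1$ candidates, and all the spaces and grids have size $O(n)$, so the computation is polynomial in $n$.

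For the corollary, put $x=\min\{n^{1/(2\beta+d)},(n\eps)^{1/(\beta+d)}\}\ge1$, and choose $j$ with $2^j\le x<2^{j+1}$. Then $2^{jd}\le n$. The squared bias is at most $4^\beta Q^2x^{-2\beta}$, and each variance term is at most $x^{-2\beta}$. \qed

\end{document}
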